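\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algpseudocode}
\usepackage[bf]{caption}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheoremstyle{boxes}{2pt}{0pt}{}{}{\bfseries}{}{\newline}
{\thmname{#1}\thmnumber{ #2}: \thmnote{#3}}
\theoremstyle{boxes}
\newtheorem{algorithm}[thm]{Algorithm}

\newcommand{\Sim}{\mathsf{Sim}}
\newcommand{\key}{\mathsf{key}}
\newcommand{\lev}{\mathsf{lev}}
\newcommand{\ord}{\mathsf{ord}}
\newcommand{\bit}{\{0,1\}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{\bf Bucket Oblivious Search:\\ Statistically Secure ORAM with Nearly Logarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
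\maketitle

\begin{abstract}
We construct a statistically secure oblivious RAM that uses no pseudorandom function and no random oracle.
For $N$ words of $\Theta(\log N)$ bits and $M\ge\log^7N$ words of client storage, its amortized overhead is $O(\log N\cdot\log^*N\cdot\log_MN)$.
The best previous bound was $O(\log^2N)$.
Ours is $o(\log^2N)$ already for polylogarithmic $M$, and for $M=N^\epsilon$ it is within a factor $O(\log^*N)$ of the Larsen--Nielsen lower bound.
If words have at least $\log N\log^*N$ bits, the overhead for $M=N^\epsilon$ is $O(\log N)$, which is optimal.
\end{abstract}

\section{Introduction}

A client that keeps its memory on a remote server can encrypt every word, but the server still sees which words are read and written.
An oblivious RAM (ORAM)~\cite{GO96} removes this leakage.
It answers a sequence of requests to an array of $N$ cells, one request at a time, and its accesses to the server reveal only the number of requests.
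The number of server accesses per request is called the \emph{overhead}.

The optimal overhead is $\Theta(\log N)$ if the client may evaluate a random or pseudorandom function for free.
It is a long-standing open problem whether the same overhead can be reached with \emph{statistical} security, where the client has only its own coins and its small storage, and the access pattern must withstand an unbounded observer.
For words of $\Theta(\log N)$ bits, the best known bound has been $O(\log^2N)$ since 2013.
In this work we improve that bound, and we settle the problem up to a factor $O(\log^*N)$ for clients with $N^\epsilon$ storage.

\subsection{State of the Affairs}

Larsen and Nielsen~\cite{LN18} proved that every online ORAM with $M$ words of client storage has overhead $\Omega(\log(N/M))$; see also~\cite{HKKS19}.
Given random hash functions, Goodrich and Mitzenmacher~\cite{GM11} reached overhead $O(\log N)$ with $M=N^\epsilon$.
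PanORAMa~\cite{PPRY18} and then OptORAMa~\cite{AKL20} reduced the client storage, the latter reaching overhead $O(\log N)$ with $M=O(1)$.
These schemes use a secret function to decide where each element is stored, and the function is too large for the client to hold unless it is pseudorandom.

Ajtai~\cite{Ajt10} and Damg\aa rd, Meldgaard and Nielsen~\cite{DMN11} showed that polylogarithmic overhead is possible without such a function.
Tree-based schemes~\cite{SCSL11,CLP14,WCS15} brought the overhead down, and Path ORAM~\cite{PathORAM} achieves $O(\log^2N)$.
They record the position of every element in a smaller ORAM, and recurse.
With $\Theta(\log N)$-bit words the recursion has depth $\Theta(\log N)$, and the lower bound applies to each of its ORAMs separately.
Client storage $N^\epsilon$ removes only a constant fraction of this recursion.
Thus, to our knowledge, no $o(\log^2N)$ bound was known even for such clients.
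Logarithmic bandwidth was known for blocks of $\Omega(\log^2N)$ bits~\cite{PathORAM}.

\subsection{Our Results}

For $\Theta(\log N)$-bit words and client storage $\log^7N\le M\le N$, our ORAM has amortized overhead
\[
O(\log N\cdot\log^*N\cdot\log_MN)
\]
and error probability $N^{-\Omega(\log N)}$ over polynomially many requests (Theorem~\ref{thm:main}).
For words of at least $\log N\log^*N$ bits, the factor $\log^*N$ disappears (Theorem~\ref{thm:wide}).
For these word sizes and $M=N^\epsilon$, with any constant $0<\epsilon<1$, the optimal overhead of statistically secure ORAM is therefore $\Theta(\log N)$.
Table~\ref{tab:compare} gives a comparison.
We do not remove the factor $\log^*N$ for $\Theta(\log N)$-bit words, and we do not improve the known bounds for constant client storage.

\begin{table}[t]
\centering
\small
\begin{tabular}{|c|c|c|c|}
\hline
Scheme & Security & Client storage & Overhead\\
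\hline
Goodrich--Mitzenmacher~\cite{GM11} & random oracle & $N^\epsilon$ & $O(\log N)$\\
OptORAMa~\cite{AKL20} & computational & $O(1)$ & $O(\log N)$\\
Chan et al.~\cite{CSLN21} & perfect & $O(1)$ & $O(\log^3N/\log\log N)$\\
Circuit ORAM~\cite{WCS15} & statistical & $O(1)$ & $O(\log^2N)\cdot\omega(1)$\\
Path ORAM~\cite{PathORAM} & statistical & polylog $N$ & $O(\log^2N)$\\
\hline
\textbf{This work} & statistical & $\log^7N$ & $O(\log^2N\log^*N/\log\log N)$\\
\textbf{This work} & statistical & $N^\epsilon$ & $O(\log N\log^*N)$\\
\textbf{This work}, $w\ge\log N\log^*N$ & statistical & $N^\epsilon$ & $O(\log N)$\\
\hline
Lower bound~\cite{LN18} & any & $N^\epsilon$ & $\Omega(\log N)$\\
\hline
\end{tabular}
\caption{\textbf{Overhead of online ORAMs.} The word size is $w=\Theta(\log N)$ unless stated otherwise. Client storage is measured in words.}
\label{tab:compare}
\end{table}

Our rebuilds use the bucket oblivious sort of Asharov, Chan, Nayak, Pass, Ren and Shi~\cite{Bucket}.
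That algorithm gives each element a random key and routes it by the bits of the key through layers of buckets.
The keys make the loads predictable, so a constant factor of slack in each bucket suffices.
We route \emph{requests} in a similar way.
Each address has a secret random key, and a request searches for its key in a tree.
A node at level $j$ covers at most a $2^{-j}$ fraction of the key space, so it is visited about once in $2^j$ requests.
We give each node a bucket of single-use copies, and we store the copies of level $j$ in a randomly permuted table that is rebuilt at intervals of about $2^j$ requests.
A node holds the positions of the copies of its children.
Each node thus stays in the one table that matches its rate of use, whereas recursion sends it through an entire ORAM after every visit.
The keys need only polylogarithmic independence, because they are used to balance loads and are never revealed.

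\paragraph{Finding an unused copy.}
A request must know how many copies of a node have been used.
This number cannot be public, and we cannot afford to update a counter at every level.
Instead, each request leaves one item at the root, and items move down the tree during rebuilds.
The number of used copies of a node is then the number of distinct keys in its range that have an item above it.
A search sees all of these items on its way down.

\paragraph{Dealing with small buckets.}
A negligible overflow probability would require buckets of nearly logarithmic size, which is too expensive.
Our buckets have size $O(\log^*N)$, and we remove a node early when its bucket starts to run out.
The $k$-th use beyond a threshold schedules the removal within a $2^{-s_k}$ fraction of the node's normal lifetime.
A further use then has probability about $2^{-s_k}$, and this pays for an exponentially larger $s_{k+1}$.
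After $\log^*N$ steps we can afford to remove the node at once.

\paragraph{Related techniques.}
The rebuild schedule is that of hierarchical ORAM~\cite{GO96}, and single-use permuted tables with lists of dummies appear in~\cite{DMN11,CNS18}.
Positions of children are stored in their parents in~\cite{GGH13,WNL14}.
Pending updates are kept along search paths in buffer trees~\cite{Arg03}, and the shape of our tree follows fractional cascading~\cite{CG86,BFF07}.
The black-box garbled RAM of Garg, Lu and Ostrovsky~\cite{GLO15} gives each tree node a supply of single-use circuits, and Ring ORAM~\cite{Ring} reshuffles a bucket early when a public counter gets too large.
Our contribution is to keep the counters and the early rebuilds secret at a cost of $O(\log^*N)$ per level, apart from the cost of sorting.

\section{Preliminaries}

\paragraph{Notations and conventions.}
We write $[N]=\{1,\ldots,N\}$, and logarithms are in base $2$.
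Let $\mathrm{tow}(0)=1$ and $\mathrm{tow}(k)=2^{\mathrm{tow}(k-1)}$.
Then $\log^*N$ is the least $k$ with $\mathrm{tow}(k)\ge N$.
We assume that $N$ is sufficiently large, and we set
\[
L=\lfloor\log N\rfloor+1,\qquad \lambda=\log^*N,\qquad Z=2L^2 .
\]

\paragraph{Random-access machines.}
The server stores words of $w=\Omega(\log N)$ bits, each large enough for a server address.
The client has private coins and $M$ words of private storage, where $\log^7N\le M\le N$.
We count the words that the client reads and writes on the server.
As usual, the \emph{access pattern} is the sequence of locations and types of these accesses; it does not include their contents.

\paragraph{Obliviousness.}
An algorithm implements a functionality with error $\varepsilon$ if there is a simulator with the following property.
The simulator is given only the input size.
For every input, the pair (access pattern, output) is within statistical distance $\varepsilon$ of the pair (simulator's output, functionality's output), whose two parts are sampled independently.

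\begin{definition}
Consider an array of $N$ cells, initially zero.
A request $(a,v)$ returns the current value of cell $a\in[N]$ and, if $v\ne\bot$, replaces it by $v$.
An \emph{online ORAM} with error $\varepsilon$ implements this functionality on sequences of $T$ requests with error $\varepsilon$, and answers each request before receiving the next.
\end{definition}

We assume $N\le T\le N^{O(1)}$, and the overhead includes the cost of the setup.

\paragraph{Bucket oblivious permutation and sort.}
The oblivious random permutation (ORP) of~\cite{Bucket} places $n$ elements in $B=\Theta(n/Z)$ buckets of size $Z$, each at most half full.
It routes the elements to random buckets through the $\log B$ levels of a butterfly network, and then permutes each bucket locally.
It outputs a uniformly random permutation of its input with error at most $B\log B\cdot e^{-Z/6}$~\cite[Section~3]{Bucket}.
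We use the following form.
Bounds of this type are known~\cite{Goo11,RS21}.

\begin{lemma}\label{lem:sort}
An array of $n\le N^2$ records of $b=O(\lambda)$ words can be randomly permuted, or sorted, with $O(nb\log_MN)$ accesses, $M/2$ words of client storage, and error $2^{-\Omega(Z)}$.
\end{lemma}

\begin{proof}
If $n\le Z$, we work locally.
Otherwise let $2^r$ be the largest power of two not exceeding $\sqrt M$.
Any $r$ consecutive levels of the butterfly split into independent groups of $2^r$ buckets.
A group occupies $O(\sqrt M\,Zb)\le M/2$ words, so the client can load it and perform all $r$ levels locally.
The ORP then takes $O(\log_MN)$ passes, and its analysis is unchanged.

To sort, we follow~\cite{Bucket}.
We break ties by input position, apply the ORP, and run a non-oblivious $2^r$-way merge sort, which also takes $O(\log_MN)$ passes.
Its accesses depend only on the relative order of its input.
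This order is uniformly random, so the simulator can sample it.
\end{proof}

\paragraph{A tail bound.}
Let $g:[N]\to\bit^L$ be a random function.
Call a set $W\subseteq[N]$ \emph{$j$-clustered} if the values $g(a)$, $a\in W$, agree in their first $j$ bits.
The next lemma is a version of the disjointness lemma of Erd\H{o}s and Tetali~\cite{ET90}.

\begin{lemma}\label{lem:tail}
Suppose that the values of $g$ are uniform and $Zr$-wise independent.
Let $\cW$ be a family of $r$-element subsets of $[N]$, and let $\mu>0$ satisfy $\mu\ge|\cW|\,2^{-j(r-1)}$.
Except with probability $2^{-Z}$, every collection of pairwise disjoint $j$-clustered sets in $\cW$ has size at most $2\mu+Z$.
\end{lemma}

\begin{proof}
Any $Z$ fixed disjoint sets in $\cW$ are all $j$-clustered with probability $2^{-j(r-1)Z}$.
So the expected number of ordered $Z$-tuples of pairwise disjoint $j$-clustered sets is at most $\mu^Z$.
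A collection of size more than $2\mu+Z$ gives more than $(2\mu)^Z$ such tuples.
The claim follows from Markov's inequality.
\end{proof}

\section{Our Construction}

We describe the tree (Section~\ref{sec:tree}) and the operations on it (Section~\ref{sec:ops}), and we bound their sizes (Section~\ref{sec:overflow}).
We then show how to perform the rebuilds obliviously (Section~\ref{sec:rebuild}), and we conclude with security and efficiency (Sections~\ref{sec:obliv} and~\ref{sec:eff}).
In this section each cell holds $O(\log N)$ bits.

We use the parameters
\[
\ell=\lceil5\log L\rceil,\qquad C=33\lambda,\qquad P_j=\lambda2^j,\qquad s_0=32\lambda,\qquad s_k=2^{s_{k-1}/4}\quad(1\le k\le\lambda).
\]
The $s_k$ are integers and $s_k\ge2s_{k-1}$.
By induction $s_k\ge32\,\mathrm{tow}(k)$, so $s_\lambda\ge L$.
The client needs only the values $\min(s_k,L)$.

Requests are numbered $t=1,\ldots,T$.
For $\ell\le j\le L$, we divide them into consecutive \emph{$j$-epochs} of $P_j$ requests.
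An $\ell$-epoch is also called a \emph{batch}.
Let $\ord(t)$ be the largest $j\in\{\ell,\ldots,L\}$ such that $P_j$ divides $t$, and let $\ord(t)=\ell-1$ if there is no such $j$.

\subsection{The Search Tree}\label{sec:tree}

\paragraph{Keys.}
The client stores a uniformly random polynomial $g$ of degree less than $Z(s_0+1)$ over $\mathrm{GF}(2^L)$.
We view addresses as distinct nonzero field elements, so the values of $g$ on $[N]$ are uniform and $Z(s_0+1)$-wise independent.
The key of address $a$ is $\key(a)=g(a)\|a$.
The \emph{key space} is $\bit^{2L}$ in lexicographic order, and a \emph{$j$-region} is the set of all strings with a given prefix of $j$ bits.

We cut the key space just before the first string of every $L$-region and just before every key.
This gives $2^L+N<2^{L+1}$ intervals, each inside one $L$-region and each containing at most one key.
These intervals are the \emph{leaves}, and they never change.

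\paragraph{Nodes and edges.}
Every node $u$ has an interval $I(u)$ and a level $\lev(u)$.
The intervals of the children of $u$ partition $I(u)$, and the children have levels larger than $\lev(u)$, though not necessarily equal to $\lev(u)+1$.
The root has level $\ell-1$, covers the whole key space, and is stored by the client.
The leaves have level $L+1$.
All other nodes are \emph{inner}.
An inner node of level $j$ has at most four children, and its interval lies inside one $j$-region.

Each inner node has a bucket of $C$ identical copies on the server.
A node is stored as the list of its outgoing edges.
The edge leading to $u$ contains
\begin{itemize}
\item $I(u)$ and $\lev(u)$;
\item the positions of the $C$ copies of $u$, if $u$ is inner;
\item a \emph{buffer} of items $(x,\text{value},\text{time})$, with distinct keys $x\in I(u)$.
\end{itemize}
For an inner node $u$, let $K(u)$ be the set of keys in $I(u)$ that have an item on the path from the root to $u$, including its last edge.
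We will maintain $|K(u)|\le C$, so no buffer has more than $C$ items.
An edge or an inner node therefore fits in a \emph{record} of $O(b)$ words, where
\[
b=\lceil\lambda\log N/w\rceil .
\]
Inner nodes are created and removed, but they are never modified.

\paragraph{Server storage.}
For each level $j\in\{\ell,\ldots,L\}$, the server stores three arrays.
The \emph{master list} holds the nodes created when the level was last rebuilt, padded to $5\cdot2^j$ records.
The \emph{table} holds $C$ copies of each of these records and $P_j$ dummy records, in random order.
The \emph{dummy list} holds the positions of the $P_j$ dummies in the table.

We also keep a \emph{log} for each $d\in\{\ell-1,\ldots,L-1\}$.
Log $d$ holds records of nodes that must be removed by the next rebuild of order at least $d$; we call $d$ their \emph{deadline}.
The client collects new log records locally.
At the end of each batch, for every $d\ge\ell$, it pads the new records of log $d$ to exactly $2^\ell$ and appends them to an array on the server.
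Log $\ell-1$ stays with the client.

\subsection{Searching and Rebuilding}\label{sec:ops}

Algorithm~\ref{alg:main} gives the two operations.
A request reads exactly one record from every table.
It follows the search path of its key until it finds an item with that key or reaches a leaf, and it reads a dummy at every level where it has no node to read.
It then leaves a new item at the root and triggers a rebuild.

A rebuild of order $i$ removes the top of the tree, together with the nodes whose deadline has come, and builds levels $i,i-1,\ldots,\ell$ anew.
For $i=\ell-1$ it only absorbs some nodes into the root, and it needs no server access.
The setup runs the last two steps of a rebuild of order $L$ on the list of edges to all leaves, with empty buffers.
We regard it as a rebuild of order $L$ at time $0$.

\begin{figure}[t]
\begin{algorithm}[Bucket Oblivious Search]\label{alg:main}
\begin{algorithmic}
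\State
\Function{Access}{$a,v$} \Comment{request number $t$}
\State $x\gets\key(a)$; \ $e\gets$ the edge of the root whose interval contains $x$.
\For{$j=\ell,\ldots,L$}
  \State Read the next position $\delta$ from the dummy list of level $j$.
  \If{$e$ has no item with key $x$, and $e$ leads to a node $u$ of level $j$}
    \State $c\gets|K(u)|+1$, computed from the edges traversed so far.
    \State Read copy $c$ of $u$; \ $e\gets$ the edge of $u$ whose interval contains $x$.
    \If{$c=s_0+k$ with $k\ge1$} \Comment{$u$ \emph{reaches stage} $k$}
      \State $d\gets\max(j-s_k,\ell-1)$.
      \State Add to log $d$ every node of level $>d$ read so far in this request.
    \EndIf
  \Else
    \State Read position $\delta$ of table $j$.
  \EndIf
\EndFor
\State $y\gets$ the value of the item of $e$ with key $x$, or $0$ if there is none.
\State If $v=\bot$, set $v\gets y$.
\State Put $(x,v,t)$ on the root's edge for $x$, replacing any item there with key $x$.
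\State If $t$ ends a batch, write the new log records to the server.
\State Run \textsc{Rebuild}$(\ord(t))$ and return $y$.
\EndFunction
\medskip
\Function{Rebuild}{$i$}
\State 1. Let $D$ consist of the root and all current nodes that have level $\le i$ or are in a log $d\le i$.
\State \hphantom{1. }Let $F$ consist of the children of nodes in $D$ that are not in $D$, ordered by interval.
\State 2. Make a list with one edge to each $u\in F$. For each key in $I(u)$ with an item above $u$,
\State \hphantom{2. }put the newest such item on this edge. Remove $D$, and empty all logs $d\le i$.
\State 3. For $j=i,i-1,\ldots,\ell$: cut the list at the boundaries of the $j$-regions, and cut each
\State \hphantom{3. }part into consecutive groups of four edges (the last may be smaller). Make each group
\State \hphantom{3. }a node of level $j$, and write the three arrays of level $j$. Replace the list by the
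\State \hphantom{3. }edges to the new nodes, with empty buffers.
\State 4. Make the list the new root.
\EndFunction
\end{algorithmic}
\end{algorithm}
\end{figure}

Apart from the stored positions, the tree and the logs are determined by $g$ and the requests.
In Lemmas~\ref{lem:inv} and~\ref{lem:abort} we study this process with no limits on the lengths of the arrays.

\begin{lemma}\label{lem:inv}
In every rebuild, $D$ contains all ancestors of its members.
Between requests, the tree has the form described in Section~\ref{sec:tree}, and the following hold.
\begin{enumerate}
\item[(a)] For each address requested so far, the item of its latest request is in the tree. Items with the same key get older along the search path.
\item[(b)] For each inner node $u$, the requests that have read $u$ have distinct keys, and these keys form $K(u)$. The $c$-th of these requests read copy $c$. Moreover, $|K(u)|<C$.
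\end{enumerate}
In particular, all answers are correct and no copy is read twice.
\end{lemma}

\begin{proof}
We use induction on time; all claims hold after the setup.
Consider a request with key $x$.
It stops at the first item with key $x$, which by (a) is the newest.
If there is no such item, the address has not been requested before.
So the answer is correct, and placing the new item at the root preserves (a).

The request reads an inner node $u$ exactly when $x\in I(u)$ and $x\notin K(u)$.
These are exactly the nodes for which the new item enlarges $K(u)$.
This preserves (b), except that $|K(u)|$ may reach $C=s_0+\lambda$.
In that case $u$ reaches stage $\lambda$.
Since $s_\lambda\ge L$, it is added to log $\ell-1$ and is removed by the rebuild that ends the request.

Now consider a rebuild of order $i$.
By induction, no earlier rebuild has removed a node without its ancestors, so the subtree of each current inner node has not changed since the node was created.
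Let $u\in D$, and let $p$ be an ancestor of $u$.
If $\lev(p)\le i$, then $p\in D$.
Otherwise $\lev(u)>i$, so $u$ is in some log $d\le i$.
The rebuild that created $p$ had order greater than $d$ and emptied log $d$.
Hence $p$ already existed, as an ancestor of $u$, when $u$ was added to that log.
The same request read $p$ and added it as well, so $p\in D$.

It follows that the intervals of $F$ partition the key space.
All nodes in $F$ have level greater than $i$, so each of these intervals lies inside one $i$-region, and Steps 3 and 4 produce a tree of the required form.
Step 2 keeps the newest removed item of each key, above the surviving items of that key.
This preserves (a), and it preserves $K(z)$ for each surviving node $z$.
The edges above a new node have empty buffers, so (b) holds for the new nodes too.
\end{proof}

\subsection{Bounding the Overflow}\label{sec:overflow}

Fix a batch.
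For $\ell-1\le i<L$, let $Y_i$ be the number of records added to logs during the batch, counted with multiplicity, that have deadline at most $i$ and level greater than $i$.
The client keeps these counters, and it aborts with {\sf overflow} as soon as one of them would exceed $2^\ell$.
Every record in log $d$ has level greater than $d$, so without overflow each log receives at most $2^\ell$ records per batch.

\begin{lemma}\label{lem:abort}
For every sequence of $T$ requests, overflow has probability at most $TL\lambda\,2^{-Z}$ over the choice of $g$.
\end{lemma}

\begin{proof}
Fix a batch, a level $j$, and a stage $k\in[\lambda]$.
Let $X_{j,k}$ be the number of nodes of level $j$ that reach stage $k$ during the batch, and let $\mu_k=\lambda^2\,2^\ell\,2^{-s_{k-1}}$.
We claim that
\begin{equation}\label{eq:X}
\Pr[X_{j,k}>2\mu_k+Z]\le2^{-Z}.
\end{equation}
The nodes of level $j$ that exist during the batch were all created at the start of the current $j$-epoch, and their intervals are disjoint.
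To each node $u$ counted by $X_{j,k}$ we assign a \emph{witness}, which is a set of addresses with keys in $I(u)$.
The witnesses are then pairwise disjoint and $j$-clustered.
By Lemma~\ref{lem:tail}, it suffices to show that they belong to a suitably small family $\cW$ that does not depend on $g$.

Suppose $k=1$.
The witness consists of the first $s_0+1$ addresses that read $u$.
They are distinct by Lemma~\ref{lem:inv}(b).
All of them are requested in the current $j$-epoch, and at least one is requested in the batch.
The family $\cW$ of all such sets satisfies
\[
|\cW|\,2^{-js_0}\le P_\ell\binom{P_j}{s_0}2^{-js_0}\le P_\ell\Bigl(\frac{e\lambda}{s_0}\Bigr)^{s_0}\le P_\ell\,2^{-s_0}\le\mu_1 .
\]

Suppose $k\ge2$, and let $d=j-s_{k-1}$.
If $d<\ell$, then a node that reaches stage $k-1$ is removed at once, so $X_{j,k}=0$.
Otherwise it is added to log $d$ and is removed by the end of the current $d$-epoch.
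Hence $u$ reaches stages $k-1$ and $k$ in the same $d$-epoch.
The witness consists of the two distinct addresses requested at these two times.
One is requested in the batch, and the other in the $d$-epoch containing the batch.
The family $\cW$ of all such pairs satisfies
\[
|\cW|\,2^{-j}\le P_\ell P_d\,2^{-j}=\mu_k .
\]
This proves \eqref{eq:X}.

By a union bound, except with probability $TL\lambda\,2^{-Z}$, we have $X_{j,k}\le2\mu_k+Z$ for all $j$, all $k$ and all batches.
Assume that this is the case.
A node of level $j$ that reaches stage $k$ contributes to $Y_i$ only if $i<j\le i+s_k$.
It then contributes at most $j-i$ records, because levels increase along a path.
Since $s_k^2=2^{s_{k-1}/2}$, we get
\[
Y_i\le\sum_{k=1}^{\lambda}\min(s_k,L)^2\,(2\mu_k+Z)
\le2\lambda^2\,2^\ell\sum_{k=1}^\lambda2^{-s_{k-1}/2}+\lambda L^2Z
\le4\lambda^2\,2^{-16\lambda}\,2^\ell+2\lambda L^4 .
\]
For large $N$ each of the last two terms is at most $2^\ell/2$, as $2^\ell\ge L^5$.
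So no overflow occurs.
\end{proof}

The same counters control the size of the tree.

\begin{lemma}\label{lem:size}
As long as no overflow occurs, a rebuild of order $i$ has $|F|\le16\cdot2^i$ and creates at most $5\cdot2^j$ nodes of each level $j\le i$.
The root has at most $8\cdot2^\ell$ edges.
\end{lemma}

\begin{proof}
We use induction on time.
If $i=L$, then $F$ is the set of leaves and $|F|<2^{L+1}$.
Let $i<L$, and let $t_0$ be the time of the last rebuild of order greater than $i$.
Call a node \emph{exposed} if its level is greater than $i$ and its parent's level is at most $i$.
Just after time $t_0$, the exposed nodes are the at most $10\cdot2^i$ nodes of level $i+1$.
Just after the current rebuild, they are the nodes of $F$.

In between, the set of exposed nodes changes only when nodes of level greater than $i$ are removed.
Taken from the top down, each such removal replaces one exposed node by at most four.
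Each removed node of this kind was added to a log $d\le i$ after time $t_0$.
The period since $t_0$ meets at most $2^{i+1-\ell}$ batches, and $Y_i\le2^\ell$ in each of them.
So there are at most $2^{i+1}$ removals, and $|F|\le10\cdot2^i+3\cdot2^{i+1}=16\cdot2^i$.

At level $j$, Step 3 turns a list of $m\le16\cdot2^j$ edges into at most $2^j+m/4\le5\cdot2^j$ nodes.
The list for level $j-1$ therefore has at most $16\cdot2^{j-1}$ edges, and the argument repeats.
The final list has at most $16\cdot2^{\ell-1}$ edges.
\end{proof}

\subsection{Oblivious Rebuild}\label{sec:rebuild}

The master lists and the logs may contain nodes that have already been removed, and the client cannot afford to mark them.
The next lemma shows that it need not do so.

Consider a rebuild of order $i$.
Let $\cS$ consist of the root and all nodes recorded in the master lists of levels at most $i$ or in the logs $d\le i$.
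Thus $D$ is the set of members of $\cS$ that are still in the tree.
Let $E$ be the set of nodes of level greater than $i$ to which some edge in $\cS$ leads.

\begin{lemma}\label{lem:stale}
\leavevmode
\begin{enumerate}
\item[(a)] The set $F$ is obtained from $E$ by keeping, for each left endpoint of an interval, the node of largest level with that endpoint.
\item[(b)] The items kept in Step 2 are obtained from the items in $\cS$ by keeping the newest item of each key.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_0$ be the time of the last rebuild of order greater than $i$, with $t_0=0$ if $i=L$.
Let $\cT_0$ be the tree just after time $t_0$.
Every member of $\cS$ was in the tree at some moment since then, and at that moment its edges led to its children.
No node of level greater than $i$ has been created since then.
Hence all members of $E$ are nodes of $\cT_0$.
Also $F\subseteq E$.

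(a) We first show that no $z\in E$ is a proper descendant in $\cT_0$ of a node $u\in F$.
Suppose that it is.
The node $u$ has been in the tree since $t_0$, so its subtree has not changed, and $z$ has had the same parent $p$ throughout.
The member of $\cS$ with an edge to $z$ must therefore be $p$.
As $p$ is still in the tree, $p\in D$.
But $u$ is $p$ or an ancestor of $p$, so $u\in D$ by Lemma~\ref{lem:inv}, a contradiction.

Two nodes of $\cT_0$ with intersecting intervals lie on a common path from the root.
So if $z\in E\setminus F$ and $I(z)$ meets $I(u)$ for some $u\in F$, then $z$ is a proper ancestor of $u$, and it has a smaller level.
Since the intervals of $F$ partition the key space, the left endpoint of $I(z)$ is the left endpoint of one such $I(u)$.
This proves (a).

(b) Step 2 keeps the newest item of each key among the nodes of $D$, and $D\subseteq\cS$.
Consider an item in a node of $\cS\setminus D$.
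That node was removed after $t_0$ by a rebuild of order at most $i$.
Just after that rebuild, some node of level at most $i$, possibly the root, held an item with the same key that was at least as new.
Requests and rebuilds of order at most $i$ preserve this property, and all current nodes of level at most $i$ are in $D$.
So the nodes in $\cS\setminus D$ contribute no additional key and no newer item.
\end{proof}

A rebuild of order $i\ge\ell$ now consists of scans and calls to Lemma~\ref{lem:sort}.
In a scan, the client writes a fixed number of records for each record it reads, using fillers when it has nothing to write.
A later sort moves the fillers to the end, and the array is truncated to the bound of Lemma~\ref{lem:size}.

\paragraph{Steps 1 and 2.}
Pad the root to $8\cdot2^\ell$ edges and log $\ell-1$ to $2^\ell$ records.
Each log $d\ge\ell$ used by the rebuild has exactly $2^d$ records.
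A scan of $\cS$ therefore produces $O(2^i)$ edges and $O(C2^i)$ items, including fillers.
Sort the edges that lead to levels greater than $i$ by left endpoint, breaking ties by decreasing level.
Keep the first edge for each endpoint, and clear its buffer.

Next, sort these edges together with all the items, by left endpoint or key.
In case of a tie, edges come first, followed by items from newest to oldest.
One scan puts the first item of each key on the preceding edge.
By Lemma~\ref{lem:stale}, this produces the list of Step 2.

\paragraph{Steps 3 and 4.}
At level $j$, one scan forms the groups, and one sort compacts them into the master list.
Write out $C$ copies of each record of the master list, followed by $P_j$ dummies, and tag each record with its \emph{index} in this array.
Apply the ORP to obtain the table.
Then scan the table to produce the pairs (index, position), and sort them by index.
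A scan of these pairs alongside the master list gives the edges to the new nodes and the dummy list.
After level $\ell$, the client reads the final list as its root.

\medskip
Thus each level $j\le i$ takes $O(1)$ scans, sorts and permutations, on arrays of $O(C2^j)$ records whose lengths depend only on $N$, $i$ and $j$.
The setup is the same, except that it obtains the leaves by sorting the $2^L+N$ cut points.

\subsection{Obliviousness}\label{sec:obliv}

\begin{lemma}\label{lem:obliv}
The construction is an online ORAM with error $N^{-\Omega(\log N)}$.
\end{lemma}

\begin{proof}
The simulator follows the public schedule of scans, log writes and reads of dummy lists.
For each sort or ORP, it runs the simulator of Lemma~\ref{lem:sort}.
For the reads of table $j$ during a $j$-epoch, it outputs a uniformly random sequence of distinct positions, independently for each level and epoch.

Consider a hybrid execution in which every sort and ORP returns the output of its ideal functionality, while its access pattern is produced by its simulator.
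There are $O(TL)$ calls, and each uses fresh coins.
Replacing them one at a time shows that the hybrid is within statistical distance $O(TL)\cdot2^{-\Omega(Z)}$ of the real execution.

Fix the requests, and fix any $g$ for which no overflow occurs.
By Lemmas~\ref{lem:inv}, \ref{lem:size} and~\ref{lem:stale}, the hybrid answers all requests correctly.
Consider a $j$-epoch.
Each request reads one record of table $j$.
The index of this record is determined by $g$ and the requests, because stored positions never affect a decision of Algorithm~\ref{alg:main}.
The indices are distinct: no copy is read twice by Lemma~\ref{lem:inv}, and each request has its own dummy.
The table is ordered by a fresh uniform permutation, which is independent of the simulated access patterns.
The positions read therefore form a uniformly random sequence of distinct positions, independently for each level and epoch.

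For such $g$, the hybrid's access pattern has exactly the simulator's distribution.
By Lemma~\ref{lem:abort}, the remaining choices of $g$ have probability at most $TL\lambda\,2^{-Z}$.
The lemma follows because $Z=2L^2$ and $T\le N^{O(1)}$.
\end{proof}

\subsection{Efficiency}\label{sec:eff}

A search reads one record and one position per level, for $O(Lb)$ accesses.
Writing the logs takes $O(L2^\ell b)$ accesses per batch, which is $O(Lb)$ per request.
A rebuild of order $i\ge\ell$ takes
\[
\sum_{j=\ell}^iO(C2^j\,b\log_MN)=O(P_i\,b\log_MN)
\]
accesses and occurs at most $T/P_i$ times.
Summing over $i$ gives $O(Lb\log_MN)$ accesses per request.
The setup takes $O(\lambda Nb\log_MN)$ accesses, which is absorbed since $T\ge N$.

The client stores $g$, the root, one search path, and at most $2^\ell$ new records for each log.
This is $O(\lambda L^6)$ words, so at least $M/2$ words remain for sorting.
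The server stores $O(C2^L)$ records.
Together with Lemma~\ref{lem:obliv}, this proves our main result.

\begin{thm}\label{thm:main}
Let $w=\Omega(\log N)$, $\log^7N\le M\le N$, and $b=\lceil\log N\log^*N/w\rceil$.
There is an online ORAM for $N$ cells of $O(\log N)$ bits that uses $M$ words of client storage and $O(Nb\log^*N)$ words of server storage.
Over $N\le T\le N^{O(1)}$ requests, it has error $N^{-\Omega(\log N)}$ and amortized overhead $O(b\log N\log_MN)$.
In particular, for $w=\Theta(\log N)$ the overhead is $O(\log N\cdot\log^*N\cdot\log_MN)$.
\end{thm}

\section{Extensions}

\subsection{Optimal Overhead for Slightly Larger Words}

When $w\ge\log N\log^*N$ we have $b=1$, but the cells in Theorem~\ref{thm:main} are shorter than a word.
To store full words, we use our construction as the position map of a non-recursive Path ORAM~\cite{PathORAM}.

We need the following facts about that scheme.
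It assigns each address a label of $\lceil\log N\rceil$ bits.
A request looks up the label of its address, replaces it by a fresh uniform label, and then reads and writes the $O(\log N)$ blocks on the tree path named by the old label.
With an unbounded stash, the answers are correct and the paths are independent and uniform.
With buckets of five blocks, after any fixed sequence of requests the stash holds more than $R$ blocks with probability at most $14\cdot0.6002^R$~\cite[Theorem~1]{PathORAM}.

\begin{thm}\label{thm:wide}
Let $w\ge\log N\log^*N$ and $\log^7N\le M\le N$.
There is an online ORAM for $N$ cells of $w$ bits with $M$ words of client storage.
Over $N\le T\le N^{O(1)}$ requests, it has error $N^{-\Omega(\log N)}$ and amortized overhead $O(\log N\log_MN)$.
For $M=N^\epsilon$, with constant $0<\epsilon<1$, this is $O(\log N)$, which is optimal.
\end{thm}

\begin{proof}
Store the labels in the ORAM of Theorem~\ref{thm:main}, reserving the value $0$ for an address that has no label yet.
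For such an address the client uses a fresh uniform label as the old one.
One request to this ORAM returns the old label and stores the new one.
The client keeps a stash of $Z$ blocks, which fits in its storage, and the stash overflows with probability at most $14T\cdot0.6002^Z$.

The requests to the position map depend only on the input addresses and the new labels, and not on the coins of the position map.
We may therefore condition on them and replace the position map by its functionality and its simulator.
What remains is Path ORAM, whose paths are simulated by independent uniform labels.
The overhead is $O(\log N)+O(\log N\log_MN)$.
Optimality follows from the $\Omega(\log(N/M))$ bound of~\cite{LN18}.
\end{proof}

\subsection{Adaptively Chosen Requests}

Theorem~\ref{thm:main} also holds if the observer chooses each request after seeing the access pattern so far.
The hybrid of Lemma~\ref{lem:obliv} is still close to the real execution, since every sort and ORP uses fresh coins.
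In the hybrid, condition on $g$ and on the observer's view.
The next index to be read from a table is then determined and has not been read before, and the unread part of the table's permutation is uniform.
So the next position is uniform among the unread positions, whatever the value of $g$.

Until an overflow occurs, the hybrid can thus be coupled exactly with an experiment in which the observer interacts with the simulator and $g$ is sampled independently.
In that experiment the requests are independent of $g$, so Lemma~\ref{lem:abort} bounds the probability of overflow as before.

\end{document}
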